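\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\wt}{\widetilde}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
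\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[The metaplectic Shalika period]{The metaplectic Shalika period and central $L$-values of $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tpi$ be a genuine cuspidal representation of the metaplectic double cover of $\GL_{2n}$, which has a cuspidal Shimura lift $\pi$ and is tempered at the bad places. We prove an exact formula for the square of the Shalika period of $\tpi$. It involves the pole of the exterior square $L$-function of $\pi$ and, in contrast with the linear group, the central value $L(1/2,\pi)$. We deduce a criterion for the nonvanishing of the period. For $n=1$ these are the theorems of Waldspurger on Fourier coefficients of half-integral weight forms. The proof rests on the Shalika period of a truncated Eisenstein series on the cover of $\GL_{4n}$.
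\end{abstract}
\maketitle

\section{Introduction}\label{section:introduction}
Let $F$ be a number field with ring of ad\`eles $\A$. Let $\psi$ be a nontrivial character of $F\backslash\A$ and $\eta$ a character of $F^*\backslash\A^*$ with $\eta^2=1$. Denote by $\wt{\GL}_{2n}$ the metaplectic double cover of Kazhdan and Patterson \cite{KP}. The Shalika subgroup $\cS$ consists of the matrices $\sm{a}{ax}{}{a}$ with $a\in\GL_n$ and $x\in\Mat_n$. Its preimage has a genuine automorphic character $\chi$, given on a suitable section by $\gamma(\det a)\eta(\det a)\psi(\tr x)$, where $\gamma$ is the Weil factor (see Section~\ref{subsection:shalika}). The metaplectic Shalika period of a genuine cusp form $\varphi$ is
\begin{align*}
\lambda(\varphi)=\int_{\cS(F)\backslash\cS(\A)^1}\varphi(h)\chi(h)^{-1}\,dh .
\end{align*}
Both this integral and the Petersson product $\langle\cdot,\cdot\rangle$ are taken with respect to measures of total mass $1$.

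The local version of $\lambda$ was discovered by Kaplan \cite{Kap} on the exceptional representations, in his study of their tensor product. He suggested that it should have applications like those of the linear Shalika model (e.g., \cite{FJ}). On the linear group, the Shalika period is nonzero exactly on the cuspidal representations which are symplectic, that is, whose exterior square $L$-function has a pole at $s=1$ \cite{JS2}. On the cover with $n=1$, the period is a Fourier coefficient of a form of half-integral weight, and Waldspurger \cite{W1,W2} proved that its square is a central $L$-value. Our goal is to extend Waldspurger's theorem to every $n$.

Let $\tpi$ be an irreducible space of genuine cusp forms on $\wt{\GL}_{2n}(\A)$, on which the squares of scalar matrices act trivially. Let $S$ be a finite set of places containing the Archimedean and dyadic ones, such that the ring $\cO_S$ of $S$-integers is principal and $\tpi,\psi,\eta$ are unramified outside $S$. We assume throughout:
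\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item $\tpi_v$ is tempered for $v\in S$;
\item $\tpi$ has a Shimura lift $\pi$, which is a cuspidal representation of $\GL_{2n}(\A)$.
\end{enumerate}
The meaning of (A2) is recalled in Section~\ref{subsection:representations}. Shimura lifts were constructed by Flicker \cite{Fl} for $n=1$, and under auxiliary hypotheses by Flicker and Kazhdan \cite{FK} for general $n$.

For $v\in S$, the representation $\tpi_v$ is induced from square-integrable representations $\delta_1,\ldots,\delta_r$, which we call its constituents. Those of $\pi_v$ are the local lifts $\Sh(\delta_i)$. A constituent $\delta$ is called \emph{distinguished} if its degree is even, the squares of scalars act on it trivially, and some matrix coefficient of $\delta$ has a nonzero integral against $\chi_v^{-1}$, over the Shalika subgroup modulo these squares.

\begin{theorem}\label{theorem:criterion}
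Consider the following conditions.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $L(s,\pi,\wedge^2)$ has a pole at $s=1$.
\item $L(1/2,\pi\otimes\eta)\ne0$.
\item For each $v\in S$, every constituent of $\tpi_v$ with a symplectic lift is distinguished.
\end{enumerate}
If all three hold, then $\lambda$ is nonzero on $\tpi$. The converse is true provided that, for $v\in S$, every constituent of $\pi_v$ of even degree $\geq4$ with a trivial central character is symplectic.
\end{theorem}

For example, if $\tpi_v$ is a principal series representation for all $v\in S$, then $\lambda\ne0$ if and only if $\pi$ is symplectic and $L(1/2,\pi\otimes\eta)\neq0$. A necessary and sufficient condition without any proviso is given in Theorem~\ref{theorem:count}.

The criterion comes from an exact formula. Put
\begin{align*}
\cL^S(s)=\frac{L^S(\frac12+s,\pi\otimes\eta)\,L^S(2s,\pi,\wedge^2)}{L^S(1+2s,\pi,\Sym^2)},\qquad
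c^S=\frac{\zeta_F^S(n+1)\cdots\zeta_F^S(2n)}{\Res_{s=1}\zeta_F^S(s)\cdot\zeta_F^S(2)\cdots\zeta_F^S(n)}.
\end{align*}
The group $\cS$ is the unit group of the algebra $\fA$ of matrices $\sm{a}{x}{}{a}$ with $a,x\in\Mat_n$. For $\Phi\in C_c^\infty(\fA(F_S))$ and $\varphi_1,\varphi_2\in\tpi$, define an integral of Godement--Jacquet type,
\begin{align*}
Z_S(s,\Phi,\varphi_1,\varphi_2)=\int_{\cS(F_S)}\Phi(h)\,\langle\tpi(h)\varphi_1,\varphi_2\rangle\,\chi(h)^{-1}|\det a|^{s}\,dh .
\end{align*}
Here $h=\sm{a}{ax}{}{a}$ and $dh=|\det a|^{-n}\,da\,dx$, with additive measures self-dual for $\psi$.

\begin{theorem}\label{theorem:formula}
The integral $Z_S$ converges for $\Re(s)>0$ and has a meromorphic continuation. If $\varphi_1,\varphi_2\in\tpi$ are unramified outside $S$, then
\begin{align*}
\Phi(0)\,\lambda(\varphi_1)\overline{\lambda(\varphi_2)}=-c^S\,\Res_{s=0}\big(\cL^S(s)\,Z_S(s,\Phi,\varphi_1,\varphi_2)\big),
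\end{align*}
and the pole on the right is at most simple. Moreover, if $\lambda\ne0$ on $\tpi$, then $\tpi$ is self-dual and occurs in the cuspidal spectrum with multiplicity one.
\end{theorem}

When $n=1$ the exterior square $L$-function is $\zeta_F$, and this is Waldspurger's formula (see also \cite{BM}). A different extension of that formula, to Whittaker coefficients on the metaplectic cover of the symplectic group, is due to Lapid and Mao \cite{LM}. For recent work on the linear Shalika period see Mao and Wan \cite{MaoWan}. We know of no earlier result relating $\lambda$ to a central value for $n>1$.

Whittaker models on the cover are not unique, so the integral of Jacquet and Shalika \cite{JS2} is not Eulerian. Instead we form an Eisenstein series on $\wt{\GL}_{4n}$ from $\tpi$ and its dual, truncate it, and integrate over the Shalika subgroup of $\GL_{4n}$. Two orbits contribute. One gives the product of two periods $\lambda$. The other, which is open, involves only the Petersson product, and is therefore Eulerian. The poles of the two contributions at $s=0$ must cancel. The standard $L$-function enters through a quadratic Gauss sum in rank one (Corollary~\ref{corollary:unramified}).

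Periods of truncated Eisenstein series and intertwining periods go back to Jacquet, Lapid and Rogawski \cite{JLR,LR}. The idea of detecting distinction by the pole at $s=0$ of an open intertwining period, and of comparing the orders of the local poles with those of $L$-factors, is that of Matringe, Offen and Yang \cite{MOY}, who treated symmetric pairs for inner forms of general linear groups. On the cover one must also determine the sign of the global intertwining operator at $s=0$ without the uniqueness of Whittaker models. We do this by a positivity argument (Lemma~\ref{lemma:sign}).

We do not prove (A1) or (A2). We also do not prove that a distinguished constituent of degree $\geq4$ has a symplectic lift. This purely local statement would remove the proviso from Theorem~\ref{theorem:criterion}.

Section~\ref{section:preliminaries} fixes the notation and describes the orbits. The local integrals are studied in Section~\ref{section:local}, and the global theorems are proved in Section~\ref{section:global}.

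\section{Preliminaries}\label{section:preliminaries}

\subsection{The groups}\label{subsection:groups}
Write $G_k=\GL_k$ and let $(\cdot,\cdot)$ be the quadratic Hilbert symbol. Over a local field of characteristic $0$, or over $\A$, let $\wt G_k$ be the double cover of \cite{KP} with twisting parameter $0$. The preimage of a subgroup $X$ is denoted $\wt X$. We use the following standard facts (\cite{KP,BLS}, see also \cite{Tk} Section~2).
\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item Unipotent subgroups have canonical lifts, compatible with conjugation. The group $K_v=G_k(\cO_v)$ for odd $v$, and the group of rational points, have lifts compatible with these. We identify all these groups with their lifts.
\item The preimage of a diagonal block $G_j$ is $\wt G_j$, and $\wt G_1=G_1\times\{\pm1\}$. Elements $g,h$ of different blocks satisfy $gh=(\det g,\det h)hg$.
\item If $z$ is a lift of a scalar matrix, then $zg=(z,\det g)^{k-1}gz$.
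\end{enumerate}
Diagonal matrices with square entries are lifted by means of (G2). For a block diagonal Levi subgroup $L$, let $L^\square$ be the subgroup in which every block has a square determinant. The blocks of $\wt L^\square$ commute.

\subsection{Representations}\label{subsection:representations}
Here the field is local. Representations are smooth and induction is normalized. Over an Archimedean field they are Fr\'echet representations of moderate growth, functionals are continuous, and spans and tensor products are completed. A quadratic twist is a twist by $\mu\circ\det$ with $\mu^2=1$.

Let $\tau$ be an irreducible genuine representation of $\wt G_k$, with $k$ even. By (G3), $\tau$ is isomorphic to its quadratic twists. Its restriction to $\wt G_k^\square$ is a sum of pairwise inequivalent irreducible representations, which are permuted transitively by $\wt G_k$.

Let $\delta$ be an irreducible genuine representation of $\wt L$, where $L=G_{k_1}\times\cdots\times G_{k_r}$. Then $\delta$ is a metaplectic tensor product of irreducible genuine representations $\delta_i$ of $\wt G_{k_i}$ \cite{Kab,Me}. In particular, $\delta$ and $\delta_1\otimes\cdots\otimes\delta_r$ have the same irreducible components on $\wt L^\square$. The factors $\delta_i$ are determined up to quadratic twists, and they determine $\delta$ up to a quadratic twist. Assume $\delta$ is square-integrable. We need two known results.
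\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item The representation of $\wt G_k$ parabolically induced from $\delta$ is irreducible (\cite{FK,KLZ}, and \cite{Hu} for $\R$). Thus every irreducible tempered representation has this form, and the $\delta_i$ are its constituents.
\item Let $Q,Q'$ be parabolic subgroups with Levi part $L$. Twist the $i$-th block by $|\det|^{e_is}$, where $e_i>e_j$ whenever $i$ precedes $j$ in $Q$ and follows it in $Q'$. The order of the pole at $s=0$ of the standard intertwining operator from $Q$ to $Q'$ is the number of such pairs for which $\delta_j$ is a quadratic twist of $\delta_i$. Its leading coefficient is bijective.
\end{enumerate}
The second follows from the first by factoring into operators of rank one, and applying the theory of Harish-Chandra and Knapp--Stein (\cite{Li,Luo,Wa}).

If $\tau$ is an unramified subquotient of a principal series, its Satake parameter is $(\alpha_1,\ldots,\alpha_k)$, where $\alpha_i$ is the scalar by which $\diag(1,\ldots,\varpi^2,\ldots,1)$, with $\varpi^2$ in place $i$, acts on the inducing representation.

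Let $\delta\mapsto\Sh(\delta)$ be the local Shimura correspondence, from square-integrable genuine representations of $\wt G_k$ to square-integrable representations of $G_k$ \cite{Fl,FK,Zou}. We use only three of its properties. It commutes with contragredients, its fibers are the classes of quadratic twists, and the central character of $\Sh(\delta)$ at $z$ is that of $\delta$ at $z^2$.

Assumption (A2) means that $\pi_v$ is unramified with the same Satake parameter as $\tpi_v$ for $v\notin S$, and that $\pi_v=\Sh(\delta_1)\times\cdots\times\Sh(\delta_r)$ for $v\in S$. A square-integrable representation of $G_k$ is symplectic if its exterior square $L$-factor has a pole at $s=0$.

\subsection{The Shalika subgroup}\label{subsection:shalika}
In $\wt G_{2k}$ put
\begin{align*}
u(x)=\sm{1}{x}{}{1},\qquad \bar u(x)=\sm{1}{}{x}{1}\qquad(x\in\Mat_k),\qquad w=u(1)\bar u(-1)u(1).
\end{align*}
For $a\in\wt G_k$, let $a'$ be its image in the upper left block and let $a''=wa'w^{-1}$, which lies in the lower right block. The element $\Delta(a)=a'a''$ depends only on the image of $a$ in $G_k$, and by (G2), $\Delta(a)\Delta(b)=(\det a,\det b)\Delta(ab)$.

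Let $\gamma(c)$ be the Weil index of $x\mapsto\psi(cx^2)$ divided by that of $x\mapsto\psi(x^2)$. Then $\gamma(cd)=\gamma(c)\gamma(d)(c,d)$, so
\begin{align*}
\chi(\pm\Delta(a)u(x))=\pm\gamma(\det a)\eta(\det a)\psi(\tr x)
\end{align*}
is a genuine character of the preimage of the Shalika subgroup of $G_{2k}$. Globally it is trivial on the rational points. For a suitable $\eta$, it is the character of \cite{Kap} (Theorem~3.1). The following properties result from (G1)--(G3).
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item The element $w$ commutes with $\Delta(a)$. Indeed $w^2$ lifts the scalar $-1$, and $(-1,c)=(c,c)$.
\item For $a=\diag(a_1,\ldots,a_r)$ we have $\Delta(a)=\prod_{i<j}(\det a_i,\det a_j)\prod_i\Delta(a_i)$, where $\Delta(a_i)$ is formed in the corresponding copy of $\wt G_{2k_i}$. Hence $\chi$ restricts to the product of the characters $\chi$ of these smaller groups.
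\item Conjugation by $E=\diag(1_k,-1_k)$ multiplies $\Delta(a)$ by $(-1,\det a)$, and carries $\chi$ to $\chi^{-1}$.
\end{enumerate}

\subsection{The orbits}\label{subsection:orbits}
Let $G=G_{2m}$ and let $P=MU$ be the upper triangular parabolic subgroup with $M=G_m\times G_m$. Put $\nu(\diag(a,b))=|\det a/\det b|$, so that $\delta_P=\nu^m$. We work with the conjugate by $w$ of the Shalika subgroup of $G$. This is the group $H$ whose preimage consists of the elements $\pm\Delta(a)\bar u(x)$. By (S1), the conjugate character, still denoted $\chi$, is unchanged on $\Delta(a)$, and $\chi(\bar u(x))=\psi(-\tr x)$.

Write $F^{2m}=W\oplus tW$ with $t^2=0$. Then $H$ is the group of automorphisms commuting with $t$, and $P\backslash G/H$ is the set of $H$-orbits of subspaces $Y$ of dimension $m$. Let $H_Y$ be the stabilizer of $Y$ in $H$, and $U_Y$ the unipotent radical of its stabilizer in $G$. Let $Y_0$ be the projection of $Y$ to $W$, and $Y_1=\{y\in W:ty\in Y\}$.

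\begin{lemma}\label{lemma:orbits}
There are finitely many orbits.
\begin{enumerate}[leftmargin=*]
\item If $Y_1\not\subset Y_0$, then $\chi$ is nontrivial on $H\cap U_Y$.
\item The subspaces with $Y_1\subset Y_0$ and $\dim Y_1=k$ form a single orbit $O_k$, where $0\leq2k\leq m$. The orbit $O_0$ is open and contains $W$, whose stabilizer is the diagonal $G_m$.
\item Let $Y\in O_k$ with $k>0$, and let $Y'=\{y\in Y:ty\in Y\}$, of dimension $2k$. Let $N_Y$ be the normal subgroup of $H_Y$ acting trivially on $Y'$, $Y/Y'$ and $F^{2m}/Y$. Then $\chi$ is trivial on $N_Y$, and $N_Y$ projects onto the unipotent radical of the stabilizer of $Y'$ in $\GL(Y)$.
\item With the same notation, $H_Y$ contains a one-parameter subgroup $z(c)$ acting by $c$ on $Y'$, and trivially on $Y/Y'$ and $F^{2m}/Y$. On it, the modulus character of $H_Y$ is the square root of that of the stabilizer of the flag $Y'\subset Y$ in $G$.
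\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:orbits}]
The elements $\bar u(x)$ act transitively on the subspaces with a given pair $(Y_0,Y_1)$. Hence the orbit is determined by $\dim Y_1$ and $\dim(Y_0\cap Y_1)$, which gives the finiteness and (2). We have $\bar u(x)\in U_Y$ if and only if $xY_0=0$ and $xW\subset Y_1$. The trace vanishes on all such $x$ only when $Y_1\subset Y_0$. This gives (1).

For the rest, write $W=W_1\oplus W_2\oplus W_3$ with dimensions $k,m-2k,k$, and take $Y=W_1\oplus W_2\oplus tW_1$. Then $Y'=W_1\oplus tW_1$. An element $a+tx$ of $N_Y$ has $a$ block upper unitriangular and $x$ strictly block upper triangular, so $\chi$ is trivial on it. The elements $1+b+tx$, with $b,x$ mapping $W_2$ to $W_1$, belong to $N_Y$ and fill the unipotent radical in (3). Finally let $z(c)$ be $c$ on $W_1$ and $1$ on $W_2\oplus W_3$. Both characters in (4) equal $|c|^{2k(m-k)}$.
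\end{proof}

Now let $m=2n$. Composing $w^{-1}$ with a permutation, we obtain $\rho\in G(\Z)$ such that $\rho H\rho^{-1}=\GL_2(\fA)$. Then $P\rho$ represents $O_n$, and $\GL_2(\fA)\cap P=(\cS\times\cS)u(\fA)$. By (S2), the character $\chi$ becomes $h_1'h_2''\mapsto\chi(h_1)\chi(h_2)$ on the preimage of $\cS\times\cS$, and it is trivial on $u(\fA)$ and $\bar u(\fA)$.

Put $\varepsilon=\sm{0}{0}{1_n}{0}$. The subspace attached to $P\bar u(\varepsilon)\rho$ is complementary to $tW$ over $\Z$. Thus
\begin{align}\label{eq:base point}
\bar u(\varepsilon)\rho=ph_0,\qquad p\in P(\Z),\quad h_0\in\bar u(\Mat_m(\Z)).
\end{align}
We choose lifts satisfying this identity. Let $h\in\GL_2(\fA)$ stabilize $P\bar u(\varepsilon)$, and let $\sm abcd$ be its reduction modulo the radical of $\fA$. Multiplying out, the Levi part of $\bar u(\varepsilon)h\bar u(-\varepsilon)$ is $\diag\big(\sm{d}{-c}{-b}{a},\sm dcba\big)$. Therefore the Levi part of $p$ conjugates the diagonal $G_m$ onto
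\begin{align}\label{eq:twisted diagonal}
\{\diag(g,EgE^{-1}):g\in G_m\},\qquad E=\diag(1_n,-1_n).
\end{align}

\section{Local intertwining periods}\label{section:local}
In this section $F$ is a local field of characteristic $0$ and $m$ is arbitrary. Let $L$ be a block diagonal Levi subgroup of $G_m$, and $\delta$ a genuine representation of $\wt L$ of finite length. Denote by $\cC(\delta)$ the space of genuine functions on the preimage of $L\times L\subset M$, spanned by
\begin{align}\label{eq:coefficient}
\xi(a'b'')=(\gamma\eta)(\det a)\,\mu(ab)\,\langle\delta(a)e,\delta^\vee(b)e^\vee\rangle,
\end{align}
where $e\in\delta$, $e^\vee\in\delta^\vee$ and $\mu$ is a character of $L/L^\square$.

Equivalently, $\cC(\delta)$ consists of the genuine functions which transform by $\chi$ under $\Delta(L)$ on the left, and such that $a\mapsto\xi(a')$ agrees on each coset of $\wt L^\square$ with a matrix coefficient of $\delta$. This space is stable under right translations. Suppose $\delta$ is irreducible with factors $\delta_i$. By the second description and (S2), $\cC(\delta)$ is spanned by products of functions in the spaces $\cC(\delta_i)$. It is a finite sum of irreducible representations with factors $\delta_1,\ldots,\delta_r,\delta_1^\vee,\ldots,\delta_r^\vee$.

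If $L=G_m$ with $m$ even, and $\tau$ is irreducible, then $\cC(\tau)$ is irreducible. Indeed, its restriction to $\wt M^\square$ is $\tau\otimes\tau^\vee$, whose components are inequivalent and permuted transitively.

For a representation $\tau$ of $\wt G_m$ put $I(\tau,s)=\Ind_{\wt P}^{\wt G}(\cC(\tau)\nu^s)$. By evaluation at the identity of $\wt M$, we regard its elements as scalar functions on $\wt G$. Define
\begin{align*}
J(f,s)=\int_{\Mat_m}f(\bar u(x))\psi(\tr x)\,dx=\int_{G_m\backslash H}f(h)\chi(h)^{-1}\,dh,\qquad f\in I(\tau,s).
\end{align*}
This converges for $\Re(s)\gg0$ and is $(\wt H,\chi)$-equivariant. On sections supported in the open orbit it is entire, and it is not the zero functional for any $s$.

First we relate $J$ to the integral of the introduction. Let $m=2n$, $\xi\in\cC(\tau)$ and $\Psi\in C_c^\infty(\Mat_m)$. We extend $\xi$ to $\wt P$ trivially on $U$. Let $f_{\xi,\Psi,s}$ be the section supported in $\wt P\bar u(\Mat_m)\rho$ and given there by
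\begin{align}\label{eq:chart section}
f_{\xi,\Psi,s}(b\,\bar u(y)\rho)=\nu(b)^{s+m/2}\xi(b)\Psi(y),\qquad b\in\wt P.
\end{align}
Put
\begin{align}\label{eq:Phi and omega}
\Phi(h)=\int_{\fA}\Psi(\varepsilon h+y)\,dy\quad(h\in\fA),\qquad \omega_\xi(h)=\chi(h_0)^{-1}\xi(p^{-1}h')\quad(h\in\wt\cS).
\end{align}
Since $\Mat_m=\varepsilon\fA\oplus\fA$, every $\Phi\in C_c^\infty(\fA)$ arises in this way. The functions $\omega_\xi$ are the restrictions to $\wt\cS$ of the matrix coefficients of $\tau$.

\begin{lemma}\label{lemma:chart}
For $\Re(s)\gg0$,
\begin{align*}
J(f_{\xi,\Psi,s},s)=\int_{\cS}\Phi(h)\omega_\xi(h)\chi(h)^{-1}|\det h|^s\,dh.
\end{align*}
If $\tau$ is tempered, the integral on the right converges absolutely for $\Re(s)>0$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:chart}]
The elements $h_0\rho^{-1}h'\bar u(y)\rho$, with $h\in\cS$ and $y\in\fA$, parametrize a dense open subset of $G_m\backslash H$. Right translation by $\rho^{-1}h_1'\rho$ takes $(h,y)$ to $(hh_1,yh_1)$, so the invariant measure is $|\det h|^{-m/2}\,dh\,dy$. No constant appears, because the parametrization is an open immersion over $\Z$. By \eqref{eq:base point},
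\begin{align*}
h_0\rho^{-1}h'\bar u(y)\rho=p^{-1}h'\bar u(\varepsilon h+y)\rho,
\end{align*}
and the formula follows.

Let $\Xi_k$ be Harish-Chandra's function on $G_k$ modulo the center $Z$, and let $\varsigma\geq1$ be a logarithmic norm modulo $Z$. The integral of $\Xi_m\varsigma^{-d}$ over $\diag(a,a)u(\Mat_n)$ is $O(\Xi_n(a)^2\varsigma(a)^{-d'})$, where $d'\to\infty$ with $d$ (\cite{W3} II.4.5, \cite{Wa} 7.2.1). Hence
\begin{align}\label{eq:Xi}
\int_{Z\backslash\cS}\Xi_m(h)\varsigma(h)^{-d}\,dh<\infty\qquad\text{for large $d$.}
\end{align}
Choose representatives $h$ modulo $Z$ whose largest entry is bounded above and below. For these, $|\det h|^{\Re(s)}=O(\varsigma(h)^{-d})$ when $\Re(s)>0$, and the integral over $Z$ is uniformly bounded. This proves the convergence.
\end{proof}

Next we describe the behavior of $J$ under parabolic induction. Let $R=LN$ be the upper triangular parabolic subgroup of $G_m$ with Levi part $L$, and let $\delta$ be irreducible. Write $\Mat_m=\mathfrak n\oplus\mathfrak l\oplus\bar{\mathfrak n}$ accordingly. Label the blocks of $L\times L$ by $1,\ldots,r,\bar1,\ldots,\bar r$. Let $Q\subset P$ be the parabolic subgroup of $G$ for this order, and $Q'$ the one for the order $1,\bar1,2,\bar2,\ldots,r,\bar r$. Let $Q''\supset Q'$ be obtained by joining each $i$ with $\bar\imath$. For $f\in\Ind_{\wt Q}^{\wt G}(\cC(\delta)\nu^s)$, regarded as a scalar function, put
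\begin{align*}
f^\natural(g)&=\int_{R\backslash G_m}f(\Delta(a)g)\chi(\Delta(a))^{-1}\,da,\\
A(s)f(g)&=\int_{\mathfrak n}f(\bar u(x)g)\,dx,\qquad
\mathcal F(g)=\int_{\mathfrak l}A(s)f(\bar u(x)g)\psi(\tr x)\,dx.
\end{align*}
The first integral is taken over a maximal compact subgroup, with total mass $1$. The operator $A(s)$ is the standard intertwining operator from $Q$ to $Q'$. The integral over $\mathfrak l$ is the product of the functionals $J$ on the spaces $I(\delta_i,s)$.

\begin{lemma}\label{lemma:induction}
The map $f\mapsto f^\natural$ is onto $I(\Ind_{\wt R}^{\wt G_m}\delta,s)$, and for $\Re(s)\gg0$,
\begin{align}\label{eq:induction}
J(f^\natural,s)=\int_{R\backslash G_m}\int_{\bar{\mathfrak n}}\mathcal F(\bar u(x)\Delta(a))\chi(\Delta(a))^{-1}\,dx\,da.
\end{align}
Assume $J$ has a meromorphic continuation on each $I(\delta_i,s)$. Then the integral \eqref{eq:induction} converges absolutely and locally uniformly in $s$, once the poles of $\mathcal F$ are cleared, and gives the meromorphic continuation of $J(f^\natural,s)$. If the leading coefficient of $A(s)$ at $s=0$ is bijective, the order of the pole of $J$ there is the sum of the orders for $A(s)$ and for the $I(\delta_i,s)$.
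\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:induction}]
Any twist of $\delta$ by a character of $L/L^\square$ is a quadratic twist, so in \eqref{eq:coefficient} it suffices to let $\mu$ factor through the determinant of $G_m$. The representation of $\wt M$ induced from $\cC(\delta)$ is then spanned by the functions $(\gamma\eta)(\det a)\mu(ab)\langle\phi(a),\phi^\vee(b)\rangle$, with $\phi\in\Ind\delta$ and $\phi^\vee\in\Ind\delta^\vee$. Averaging over $R\backslash G_m$ turns them into the functions \eqref{eq:coefficient} for $\Ind\delta$. This proves the surjectivity. Conjugation by $\Delta(a)$ preserves $\psi(\tr x)\,dx$, so \eqref{eq:induction} follows from Fubini's theorem.

We turn to the convergence. The function $\mathcal F$ is left invariant under the unipotent radical of $Q''$. Hence $\phi_g(x)=\mathcal F(\bar u(x)g)\psi(\tr x)$ is a function on $\Mat_m/(\mathfrak n\oplus\mathfrak l)$, and for $y\in\mathfrak n$ and $x_1\in\bar{\mathfrak n}$,
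\begin{align}\label{eq:exchange}
\phi_{(1+y)'g}(x)=\psi(-\tr xy)\,\phi_g(x+xy),\qquad \phi_{\bar u(x_1)g}(x)=\phi_g(x+x_1).
\end{align}
We use this as in the exchange of roots of \cite{GRS}. Take $y$ in the block $(i,j)$, where $i<j$. Then $\tr xy=\tr x_{ji}y$, while $xy$ modulo $\mathfrak n\oplus\mathfrak l$ involves only the blocks $x_{li}$ with $l>j$. Let $g$ vary in a compact set.

If $F$ is $p$-adic, take $y$ small. Descending induction on $j$ shows that each $x_{ji}$ is bounded on the support of $\phi_g$, independently of $s$. If $F$ is Archimedean, differentiate \eqref{eq:exchange}. The same induction expresses the product of $\phi_g$ with any polynomial as a function of the same kind, attached to a right derivative of $\mathcal F$. All these derivatives have moderate growth with a common exponent, locally uniformly in $s$. Hence $\phi_g$ decreases rapidly. The convergence and the continuation follow.

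It remains to check that \eqref{eq:induction} does not annihilate the leading coefficient of $\mathcal F$. By the bijectivity, we may choose the leading coefficient of $A(s)f$ freely. Let $\bar N''$ be the unipotent radical opposite to $Q''$, and take sections supported in $\wt Q''\bar N''$. The product of the leading coefficients of the functionals on the $I(\delta_i,s)$ is nonzero. Therefore the leading coefficient of $\mathcal F$ can be any function in $C_c^\infty(\bar N'')$ on $\bar N''$. Now rewrite the integral over $R\backslash G_m$ as an integral over the group $\bar N$ opposite to $N$. Then \eqref{eq:induction} is the integral of that function over the closed subgroup $\bar u(\bar{\mathfrak n})\Delta(\bar N)$ of $\bar N''$, and can be made nonzero.
\end{proof}

\begin{corollary}\label{corollary:unramified}
Assume the residual characteristic is odd and $\psi,\eta,\tau$ are unramified. Let $\pi$ be the unramified representation of $G_m$ with the Satake parameter of $\tau$. For an unramified $f\in I(\tau,s)$ and $\Re(s)\gg0$,
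\begin{align*}
J(f,s)=\frac{L(\frac12+2s,\pi\otimes\eta)\,L(4s,\pi,\wedge^2)}{L(1+4s,\pi,\Sym^2)}\,f(1).
\end{align*}
\end{corollary}
\begin{proof}[Proof of Corollary~\ref{corollary:unramified}]
Let $q$ be the order of the residue field. Apply Lemma~\ref{lemma:induction} with $L$ the diagonal torus, and write $f=f_1^\natural$ with $f_1$ unramified. Then $f_1(1)=f(1)$. The argument following \eqref{eq:exchange} confines $x$ in \eqref{eq:induction} to integral matrices, so $J(f,s)=\mathcal F(1)$. By the Gindikin--Karpelevich formula (\cite{KP} Proposition~I.2.4),
\begin{align*}
A(s)f_1(1)=\prod_{i<j}\frac{1-\alpha_i\alpha_jq^{-1-4s}}{1-\alpha_i\alpha_jq^{-4s}}\,f(1).
\end{align*}

The integral over $\mathfrak l$ involves $m$ commuting copies of $\wt{\mathrm{SL}}_2$. In the $i$-th one, for $|x|>1$ and $c=-1/x$,
\begin{align*}
\bar u(x)=u(1/x)\,c'w(c')^{-1}\,u(1/x)=u(1/x)\,(c^2)'\Delta(c^{-1})\,w\,u(1/x).
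\end{align*}
Thus, when $|x|=q^j$ with $j>0$, the element $\bar u(x)$ multiplies the value of $A(s)f_1$ by $(\alpha_iq^{-1-2s})^j\gamma(-x)\eta(x)$. The integral against $\psi(x)$ vanishes for $j\geq2$. For $j=1$ we have $\gamma(-x)=q^{-1/2}\sum_y\psi(-xy^2)$, where $y$ runs over the residue field, and so
\begin{align*}
\int_{|x|=q}\gamma(-x)\psi(x)\,dx=q^{-1/2}(2q-q)=q^{1/2}.
\end{align*}
The $i$-th integral therefore contributes
\begin{align*}
1+\eta(\varpi)\alpha_iq^{-1/2-2s}=\frac{1-\alpha_i^2q^{-1-4s}}{1-\eta(\varpi)\alpha_iq^{-1/2-2s}}.
\end{align*}
Multiplying all the factors gives the formula.
\end{proof}

We can now compute the order of the pole at any place.

\begin{theorem}\label{theorem:local pole}
Let $\tau$ be an irreducible tempered genuine representation of $\wt G_m$, with constituents $\delta_1,\ldots,\delta_r$. Then $J(\cdot,s)$ extends to a meromorphic family of functionals on $I(\tau,s)$. The order of its pole at $s=0$ is
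\begin{align*}
\#\{i<j:\text{$\delta_j$ is a quadratic twist of $\delta_i^\vee$}\}+\#\{i:\text{$\delta_i$ is distinguished}\}.
\end{align*}
\end{theorem}
\begin{proof}[Proof of Theorem~\ref{theorem:local pole}]
We first isolate the case $r=1$.
\begin{claim}\label{claim:square-integrable}
Let $\delta$ be a square-integrable genuine representation of $\wt G_m$. Then $J$ has a meromorphic continuation on $I(\delta,s)$. At $s=0$ it has a simple pole if $\delta$ is distinguished, and otherwise it is holomorphic and nonzero.
\end{claim}
Granted this, apply Lemma~\ref{lemma:induction}, using (R1). The pairs of blocks ordered differently by $Q$ and $Q'$ are $(j,\bar\imath)$ with $i<j$. By (R2), the order of the pole of $A(s)$ is the first term in the theorem, and its leading coefficient is bijective. The claim supplies the second term.

\begin{proof}[Proof of Claim~\ref{claim:square-integrable}]
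We begin with the continuation. Assume $F$ is Archimedean, so that $m\leq2$. For $m=1$, $J$ is a Jacquet integral and is entire, for any character $\delta$. For $m=2$, embed $\delta$ in a principal series and apply Lemma~\ref{lemma:induction}.

Assume $F$ is $p$-adic, and filter $I(\delta,s)$ by the orbits. The subquotient for an orbit as in Lemma~\ref{lemma:orbits}(1) has no $(\wt H,\chi)$-equivariant functional. Consider $O_k$ with $k>0$. By parts (3) and (4) of that lemma, an equivariant functional on its subquotient yields a nonzero quotient of the normalized Jacquet module of $\delta$ of type $(2k,m-2k)$, on which $z(c^2)$ acts by a character of absolute value $|c|^{-4k\Re(s)}$. This is impossible for generic $s$. Hence for such $s$, an equivariant functional is determined by its values on the sections supported in $O_0$. By Bernstein's principle (see \cite{Ban}), $J$ is rational in $q^{-s}$.

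Now let $F$ be arbitrary and $s=0$. An orbit other than $O_0$ and $O_{m/2}$ supports no equivariant functional. In the $p$-adic case this follows from the last paragraph, since Casselman's criterion excludes $0<2k<m$. In the Archimedean case such an orbit is as in Lemma~\ref{lemma:orbits}(1). There $H\cap U_Y$ acts trivially on $\cC(\delta)$ and unipotently on the transversal jets, while $\chi$ is nontrivial on it.

Suppose $J$ has a pole at $s=0$. Its leading coefficient is a nonzero equivariant functional which vanishes on the sections supported in $O_0$. Thus $m$ is even, and the support of this functional contains $O_{m/2}$. In particular it is nonzero on some section \eqref{eq:chart section}. It is therefore enough to find the order of the pole on these sections.

Use Lemma~\ref{lemma:chart}, and integrate first over the group $Z^2$ of squares of scalars, with representatives $h$ chosen as in the proof of that lemma. The inner integral is a Tate integral. As $s\to0^+$, it is bounded uniformly in $h$ if $Z^2$ acts nontrivially on $\delta$. Otherwise it equals $c_0\Phi(0)/s+O(1)$ with $c_0>0$. Moreover $|\det h|^s=1+O(s\varsigma(h))$, and $\omega_\xi=O(\Xi_m\varsigma^{-d})$ for all $d$. By \eqref{eq:Xi}, $J(f_{\xi,\Psi,s},s)$ is bounded in the first case, and in the second it equals
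\begin{align*}
\frac{c_0\Phi(0)}{s}\int_{Z^2\backslash\cS}\omega_\xi(h)\chi(h)^{-1}\,dh+O(1).
\end{align*}
The claim follows from the definition of a distinguished representation.
\end{proof}
\end{proof}

\section{Global periods}\label{section:global}
Now $F$ is a number field and $m=2n$. Ad\`elic groups carry their Tamagawa measures, and $K^S=\prod_{v\notin S}K_v$. A subscript $S$ indicates points over $F_S$. We write $[X]$ for $X(F)\backslash X(\A)^1$.

\subsection{The cuspidal data}\label{subsection:data}
We need an automorphic metaplectic tensor product (cf.\ \cite{Tk}). Since the blocks have even size, there is a short construction. The ring $\cO_S$ is principal, so the determinant divides $G_m(F)\backslash G_m(\A)/K^S$ into open pieces, indexed by the finite group $\mathfrak X=F_S^*/\cO_S^*F_S^{*2}$.

Let $V$ be the space of $K^S$-fixed vectors in an irreducible cuspidal realization of $\tpi$ or of $\tpi^\vee$. A character of $\mathfrak X$ has the form $(D,\cdot)$ with $D\in F^*$. By (G3), multiplication by $(D,\det g)$ is right translation by the rational scalar $D$. Hence $V=\bigoplus_{a\in\mathfrak X}V_a$, where $V_a$ consists of the forms supported in the piece $a$, and this decomposition depends only on the abstract representation. A form in $V_1$ is determined by its restriction to $\wt G_{m,S}^\square$.

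Given two such spaces, let $\sigma(V,V')$ be the space of genuine functions $\xi$ on $M(F)\backslash\wt M(\A)$, unramified outside $S$, with the following property. For every $b\in\wt M_S$, the function $(g_1,g_2)\mapsto\xi(g_1'g_2''b)$ on $\wt G_{m,S}^\square\times\wt G_{m,S}^\square$ belongs to $V_1\otimes V_1'$.

According to supports, $\sigma(V,V')=\bigoplus_{a,b\in\mathfrak X}\sigma_{a,b}$, and $\sigma_{1,1}=V_1\otimes V_1'$. The element $\varphi\otimes\varphi'$ of $\sigma_{1,1}$ takes the value $\varphi(g_1)\varphi'(g_2)$ at $g_1'g_2''$, for all ad\`elic $g_1,g_2$ with square determinants. Thus $\sigma(V,V')$ consists of cusp forms, with the Satake parameters of $V$ and $V'$. As a representation of $\wt M_S^\square$ we have $\sigma_{a,b}\cong V_a\otimes V_b'$. The irreducible components of $\sigma(V,V')$ on this group are therefore inequivalent and permuted transitively. So $\sigma(V,V')$ is an irreducible representation of $\wt M_S$, and it is tempered by (A1).

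The operator $\iota\xi(b)=\xi(w^{-1}bw)$ maps $\sigma(V,V')$ to $\sigma(V',V)$. It takes $\sigma_{a,b}$ to $\sigma_{b,a}$, and $\iota(\varphi\otimes\varphi')=\varphi'\otimes\varphi$.

\subsection{The Eisenstein series}\label{subsection:Eisenstein}
Assume $V$ comes from a realization of $\tpi$, and put $\sigma=\sigma(V,V')$. A section is a smooth function $f$ on $U(\A)M(F)\backslash\wt G(\A)/K^S$, such that $b\mapsto\nu(b)^{-m/2}f(bg)$ belongs to $\sigma$ for all $g\in\wt G_S$. Extend $\nu$ to $G(\A)$ by the Iwasawa decomposition and put $f_s=\nu^sf$. Let $\mathcal E(f,s)$ be the Eisenstein series of $f_s$ and $M(s)$ the intertwining operator. Both are holomorphic at $s=0$, and $M(0)^2=1$ (\cite{MW} Chapter~IV).

Put
\begin{align*}
f_s^\Delta(g)=\int_{[G_m]}f_s(\Delta(a)g)\chi(\Delta(a))^{-1}\,da,\qquad
J(f,s)=\int_{\Mat_m(\A)}f_s^\Delta(\bar u(x))\psi(\tr x)\,dx.
\end{align*}
In each local variable $f_s^\Delta$ belongs to $I(\tpi_v,s)$, by the second description of $\cC(\tpi_v)$. Corollary~\ref{corollary:unramified} gives
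\begin{align}\label{eq:Euler}
J(f,s)=\cL^S(2s)\,J_S(f_s^\Delta,s),
\end{align}
where $J_S$ is the product of the local functionals at the places of $S$. By Theorem~\ref{theorem:local pole}, $J$ is a meromorphic family of continuous functionals.

Let $H_\rho=H\cap\rho^{-1}P\rho$. Denote by $\lambda\otimes\lambda$ the integral over $[\cS]\times[\cS]$ against the inverse of $\chi\otimes\chi$, and define
\begin{align*}
C(f)=\int_{H_\rho(\A)\backslash H(\A)}(\lambda\otimes\lambda)\big(f(\cdot\,\rho h)\big)\chi(h)^{-1}\,dh.
\end{align*}
The integrand has the required equivariance by Lemma~\ref{lemma:orbits}(4).

\begin{lemma}\label{lemma:residue}
The integral $C(f)$ converges and is continuous in $f$. The pole of $J(f,s)$ at $s=0$ is at most simple, and
\begin{align*}
\Res_{s=0}J(f,s)=\tfrac14\big(C(M(0)f)-C(f)\big).
\end{align*}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:residue}]
For $\Re(s)$ and $T$ large, the truncated series $\Lambda^T\mathcal E(f,s)$ is the sum over $P(F)\backslash G(F)$ of the left translates of
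\begin{align*}
f_s\cdot\mathbf 1_{\nu\leq T}-(M(s)f)_{-s}\cdot\mathbf 1_{\nu>T}.
\end{align*}
Cusp forms decrease rapidly. Hence, for $\Re(s)$ large, each of the two terms is bounded by a large negative power of the height on $U(\A)M(F)\backslash G(\A)^1$, times a continuous seminorm of $f$. The corresponding sums of absolute values are then bounded on $[G]$ (see \cite{BCZ} Section~2.4). Since $[H]$ has finite volume, we may integrate over $[H]$ against $\chi^{-1}$ one orbit at a time.

We use Lemma~\ref{lemma:orbits}. An orbit with $Y_1\not\subset Y_0$ contributes $0$, by integration over $H\cap U_Y$. So does $O_k$ for $0<k<n$, by integration over $N_Y$ and cuspidality. On $H(\A)$ we have $\nu\leq1$, so $O_0$ contributes $J(f,s)$.

For $O_n$, integrate first over the Levi part of $H_\rho$, which is $G_n\times G_n$. Let $y$ and $y^{-1}$ be the absolute values of the two determinants. The modulus characters cancel, $\nu$ equals $y^4$, and the measure is $dy/y$. The integrals over $y$ give $T^{s}/4s$ and $T^{-s}/4s$. The remaining integrals are $C(f)$ and $C(M(s)f)$, which converge and are continuous by Fubini's theorem. Altogether
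\begin{align*}
\int_{[H]}\Lambda^T\mathcal E(f,s)(h)\chi(h)^{-1}\,dh=J(f,s)+\frac{T^{s}}{4s}C(f)-\frac{T^{-s}}{4s}C(M(s)f).
\end{align*}

Suppose $f$ is finite under the maximal compact subgroup. The truncated series decreases rapidly, locally uniformly in $s$ away from its poles (\cite{MW} I.2.13). So the identity holds for all $s$, and its left side is holomorphic at $0$. This proves the lemma for such $f$, and the general case follows by continuity.
\end{proof}

\begin{lemma}\label{lemma:sign}
If $V'=V$, then $M(0)=-1$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:sign}]
By (R1), the sections form an irreducible representation of $\wt G_S$. Hence $M(0)$ is a scalar $\kappa=\pm1$. Regard sections as $\sigma$-valued functions on $\wt G_S$. By the Gindikin--Karpelevich formula, $M(s)=r^S(s)M_S(s)$, where
\begin{align*}
r^S(s)=\frac{L^S(4s,\pi\times\pi^\vee)}{L^S(1+4s,\pi\times\pi^\vee)},\qquad M_S(s)f(g)=\iota\int_{\Mat_m(F_S)}f(w^{-1}u(x)g)\,dx.
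\end{align*}
Since $\sigma$ is tempered, this integral converges for $s>0$.

The complete function $L(s,\pi\times\pi^\vee)$ has simple poles at $0$ and $1$ \cite{JS1}, and root number $1$ (see \cite{BH}). Hence $L(s,\pi\times\pi^\vee)/L(1+s,\pi\times\pi^\vee)$ is negative at $s=0$. For $v\in S$ the local factors are positive on $s>0$, because $\pi_v$ is tempered. Therefore $r^S(s)<0$ for small $s>0$.

Take $0\ne\varphi\in V_1$, $\xi=\varphi\otimes\varphi$, and a nonzero $\Psi\geq0$ in $C_c^\infty(\Mat_m(F_S))$. Let $f^{(s)}$ be the section with parameter $s$, supported in $\wt P_S\bar u(\Mat_m(F_S))$, such that $f^{(s)}(\bar u(y))=\Psi(y)\xi$. Conjugating the identity $w^{-1}u(1)=u(-1)\bar u(1)$ by $x'$, we see that for invertible $x$,
\begin{align*}
w^{-1}u(x)\in U\cdot(w^{-1}x'w)(x')^{-1}\,\bar u(x^{-1}).
\end{align*}
Also $\iota\,\sigma(w^{-1}x'w)=\sigma(x')\,\iota$. Put $\xi_x=\sigma(x')^{-1}\xi$ and compute the invariant Hermitian pairing on the open cell. For $s>0$,
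\begin{align*}
\langle M_S(s)f^{(s)},f^{(s)}\rangle=\iint\Psi(y+x^{-1})\Psi(y)\,\langle\iota\xi_x,\xi_x\rangle\,|\det x|^{-2s-m}\,dx\,dy.
\end{align*}

We have $\xi_x\in\sigma_{a,1}$ and $\iota\xi_x\in\sigma_{1,a}$, where $a$ is the class of $\det x$ in $\mathfrak X$. If $a\neq1$ these vectors are orthogonal. If $a=1$, then $\xi_x=\varphi_x\otimes\varphi$ with $\varphi_x=\tpi(x)^{-1}\varphi$, and $\langle\iota\xi_x,\xi_x\rangle=|\langle\varphi,\varphi_x\rangle|^2$. The integrand is thus nonnegative. It follows that $\langle M(s)f^{(s)},f^{(s)}\rangle\leq0$ for small $s>0$. Letting $s\to0$ we obtain $\kappa\|f^{(0)}\|^2\leq0$, so $\kappa=-1$.
\end{proof}

\subsection{The main results}\label{subsection:main}
\begin{proof}[Proof of Theorem~\ref{theorem:formula}]
The convergence and continuation of $Z_S$ follow from Lemma~\ref{lemma:chart} and Theorem~\ref{theorem:local pole}.

Let $\xi\in\sigma(V,V')$, and choose $\Psi\in C_c^\infty(\Mat_m(F_S))$ giving $\Phi$ as in \eqref{eq:Phi and omega}. Define a holomorphic family of sections $f^{(s)}$ by \eqref{eq:chart section} on $\wt G_S$. By \eqref{eq:Euler} and Lemma~\ref{lemma:chart},
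\begin{align}\label{eq:J on chart}
J(f^{(s)},s)=\cL^S(2s)\int_{\cS(F_S)}\Phi(h)\omega(h)\chi(h)^{-1}|\det h|^s\,dh,
\end{align}
where, since $p$ and $h_0$ are rational and integral,
\begin{align*}
\omega(h)=\int_{[G_m]}\xi(p\Delta(g)p^{-1}h')\chi(\Delta(g))^{-1}\,dg.
\end{align*}
If $\xi=\varphi\otimes\varphi'\in\sigma_{1,1}$, the integrand can be evaluated at points $g$ of square determinant. Then \eqref{eq:twisted diagonal} gives
\begin{align}\label{eq:omega}
\omega(h)=\int_{[G_m]}\varphi(gh)\varphi'(EgE^{-1})\,dg.
\end{align}

Next we compute $C(f^{(0)})$. Use the coordinates $\rho^{-1}\bar u(y)\rho$, $y\in\fA$, on $H_\rho\backslash H$. The groups $H$ and $H_\rho$ have character lattices of ranks $1$ and $2$, so the quotient of their Tamagawa measures is
\begin{align*}
\Res_{s=1}\zeta_F^S(s)\prod_{v\in S}dy_v\prod_{v\notin S}\zeta_v(1)^{-1}dy_v.
\end{align*}
The places of $S$ contribute $\Phi(0)$. For $v\notin S$, the argument following \eqref{eq:exchange}, with two blocks of size $n$, confines the integrand to the integral points of $H_\rho\backslash H$. This variety is a vector bundle over the Grassmannian of $n$-planes in $F^{2n}$, and its integral points have volume $\prod_{i=1}^n\zeta_v(i)/\zeta_v(n+i)$. Hence
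\begin{align}\label{eq:C on chart}
C(f^{(0)})=(c^S)^{-1}\,\Phi(0)\,(\lambda\otimes\lambda)(\xi).
\end{align}

Now let $V$ come from the given space $\tpi$, and let $\overline V$ be its complex conjugate. We also write $\lambda\ne0$ to mean that $\lambda$ is nonzero on $\tpi$.
\begin{claim}\label{claim:unramified vector}
If $\lambda\ne0$, then $\lambda$ is nonzero on $V_1$.
\end{claim}
\begin{claim}\label{claim:multiplicity}
If $\lambda\neq0$, then $\tpi$ is self-dual and has multiplicity one. In particular $\overline V=V$.
\end{claim}
Both are proved below. Take $V'=\overline V$. We assert that for all sections,
\begin{align}\label{eq:main identity}
\Res_{s=0}J(f,s)=-\tfrac12C(f).
\end{align}
If $\lambda\neq0$, this follows from Claim~\ref{claim:multiplicity} and Lemmas~\ref{lemma:residue} and \ref{lemma:sign}. If $\lambda=0$, then $\lambda\otimes\lambda$ vanishes on $\sigma(V,\overline V)$ and on $\sigma(\overline V,V)$, and both sides are $0$ by Lemma~\ref{lemma:residue}.

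Assume $\varphi_1,\varphi_2\in V_1$. Put $\varphi_2^*(g)=\overline{\varphi_2(E^{-1}gE)}$ and $\xi=\varphi_1\otimes\varphi_2^*$. By \eqref{eq:omega}, $\omega(h)=\langle\tpi(h)\varphi_1,\varphi_2\rangle$, so \eqref{eq:J on chart} is $\cL^S(2s)Z_S(2s,\Phi,\varphi_1,\varphi_2)$. By (S3), $(\lambda\otimes\lambda)(\xi)=\lambda(\varphi_1)\overline{\lambda(\varphi_2)}$. The pole of $J$ is at most simple, so \eqref{eq:main identity} applies to the family $f^{(s)}$. Together with \eqref{eq:C on chart} it gives the formula. The factor $\frac12$ is cancelled by the change of variable from $2s$ to $s$.

In general, decompose $\varphi_1$ and $\varphi_2$ according to $\mathfrak X$. The elements of $\cS$ have square determinants, so components with different indices contribute to neither side. It remains to treat $\varphi_1,\varphi_2\in V_a$ with $a\ne1$, when the left side is $0$. Write $\varphi_i=\tpi(x)\phi_i$ with $\phi_i\in V_1$ and $x\in\wt G_{m,S}$. Let $\xi$ be the translate of $\phi_1\otimes\phi_2^*$ by a lift of $\diag(x,ExE^{-1})$. Then $\omega(h)$ is a nonzero constant multiple of $\langle\tpi(h)\varphi_1,\varphi_2\rangle$, while $(\lambda\otimes\lambda)(\xi)=0$. Thus the right side is $0$ as well.

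\begin{proof}[Proof of Claim~\ref{claim:unramified vector}]
Since $\lambda$ vanishes on $V_a$ for $a\ne1$, it suffices to prove a local statement. Let $v\notin S$ and $\tau=\tpi_v$. We show that a $(\wt\cS,\chi)$-equivariant functional $l$ on $\tau$, which vanishes on the unramified vector $e$, is zero. The argument is the usual one for unramified Shalika functions (cf.\ \cite{BF}).

Put $\mathcal W(g)=l(\tau(g)e)$. By the Iwasawa and Cartan decompositions, $\mathcal W$ is determined by its values at the elements $d_\mu=(\varpi^\mu)'$, where $\mu_1\geq\cdots\geq\mu_n$. Equivariance under $u(\Mat_n(\cO_v))$ shows that $\mathcal W(d_\mu)=0$ unless $\mu_n\geq0$. Let $a$ be a diagonal matrix with unit entries. By (G2), the commutator of $\Delta(a)$ with $d_\mu$ is $\prod_i(a_i,\varpi)^{\mu_i}$. Hence $\mathcal W(d_\mu)=0$ unless all $\mu_i$ are even.

Suppose $\mathcal W\ne0$. Among the $\mu$ with $\mathcal W(d_\mu)\neq0$, choose one for which $|\mu|=\sum_i\mu_i$ is minimal, and which is then minimal in the dominance order. Since $\mu$ is even, the double coset $K_vd_\mu^{-1}K_v$ supports a genuine Hecke operator, and so does its inverse. These operators act on $e$ by scalars. We apply the operator of $K_vd_\mu K_v$ and evaluate at the identity. As $\mathcal W(1)=0$, the sum of the values of $\mathcal W$ on the cosets $gK_v$ in this double coset vanishes.

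Take representatives $g=\sm{b_1}{x}{}{b_2}$. They are integral, and the valuations of $\det b_1$ and $\det b_2$ add up to $|\mu|$. The value $\mathcal W(g)$ is a multiple of $\mathcal W((b_2^{-1}b_1)')$. By the minimality of $|\mu|$, it vanishes unless $\det b_2$ is a unit, and then we may take $b_2=1$. In that case $g=u(x)b_1'$ with $x$ integral, so $b_1$ has elementary divisors $\mu$. Writing $b_1=k_1\varpi^\mu k_2$, we may take $g=u(x)\Delta(k_1)d_\mu\in K_vd_\mu$, and then $\mathcal W(g)=\mathcal W(d_\mu)$. The sum is therefore a positive multiple of $\mathcal W(d_\mu)$, a contradiction. Thus $\mathcal W=0$, and $l=0$ because $e$ generates $\tau$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:multiplicity}]
Let $\mathcal M$ be the finite-dimensional space of equivariant maps from the abstract representation $\tpi$ to cusp forms. For $0\ne j\in\mathcal M$, use the image of $j$ for both $V$ and $V'$. By Lemmas~\ref{lemma:residue} and \ref{lemma:sign}, the residue of \eqref{eq:J on chart} is $-\frac12$ times \eqref{eq:C on chart}. For the given realization $j_0$ we can choose, by Claim~\ref{claim:unramified vector}, a vector $e$ with $j_0e\in V_1$ and $\lambda(j_0e)\ne0$. With $\xi=j_0e\otimes j_0e$ and $\Phi(0)\neq0$, it follows that \eqref{eq:omega} is not identically zero.

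Hence $\tpi$ carries a nonzero invariant symmetric bilinear form $\beta$, given by $\beta(e_1,e_2)=\int_{[G_m]}j_0e_1\cdot j_0e_2$. Define $B$ on $\mathcal M$ by
\begin{align*}
\int_{[G_m]}je_1\cdot j'e_2=B(j,j')\beta(e_1,e_2).
\end{align*}
The form $B$ is symmetric. It is nondegenerate, because the complex conjugate of a realization of $\tpi$ is again a realization of $\tpi$. The identity above, for $\xi=je\otimes je$, reads $\lambda(je)^2=c\,B(j,j)$. Here $c$ is independent of $j$, and $c\neq0$ by taking $j=j_0$. Thus $B$ has rank one, and $\dim\mathcal M=1$.
\end{proof}
\end{proof}

For $v\in S$, let $a_v$ be the number of symplectic constituents of $\pi_v$ and $b_v$ the number of distinguished constituents of $\tpi_v$, counted with multiplicities. Put $t(\pi)=0$ if $\pi$ is symplectic, $t(\pi)=1$ if $\pi$ is not self-dual, and $t(\pi)=2$ otherwise.

\begin{theorem}\label{theorem:count}
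We have
\begin{align*}
\ord_{s=1/2}L(s,\pi\otimes\eta)+t(\pi)\geq\sum_{v\in S}(b_v-a_v),
\end{align*}
with equality if and only if $\lambda$ is nonzero on $\tpi$.
\end{theorem}
\begin{proof}[Proof of Theorem~\ref{theorem:count}]
Take $\sigma=\sigma(V,\overline V)$. The pole of the family $J$ at $s=0$ is at most simple. By \eqref{eq:main identity}, \eqref{eq:C on chart} and Claim~\ref{claim:unramified vector}, it is present exactly when $\lambda\ne0$. We compute the order of $J$ from \eqref{eq:Euler}.

Integration over the diagonal gives a nonzero map from $\sigma$ to $\bigotimes_{v\in S}\cC(\tpi_v)$. It is an isomorphism, since both spaces are irreducible. Let $r_v$ be the number of pairs of mutually dual constituents of $\pi_v$. By Theorem~\ref{theorem:local pole} and the properties of $\Sh$, the order of the pole of $J_S$ is $\sum_{v\in S}(r_v+b_v)$.

The factor $L(s,\pi_v,\wedge^2)$ is the product of the exterior square factors of the constituents and the Rankin--Selberg factors of their pairs. Its pole at $s=0$ has order $r_v+a_v$. By the functional equation \cite{Sh1},
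\begin{align*}
\ord_{s=0}L^S(s,\pi,\wedge^2)=\ord_{s=1}L^S(s,\pi^\vee,\wedge^2)+\sum_{v\in S}(r_v+a_v).
\end{align*}
The partial exterior and symmetric square $L$-functions do not vanish at $s=1$ \cite{Sh2}. Their product has a simple pole there if $\pi$ is self-dual, and no pole otherwise \cite{JS1}. The local standard $L$-factors at $v\in S$ are finite and nonzero at $1/2$. Therefore
\begin{align*}
\ord_{s=0}J=\ord_{s=1/2}L(s,\pi\otimes\eta)+t(\pi)-1+\sum_{v\in S}(a_v-b_v).
\end{align*}
This number is at least $-1$, with equality if and only if $\lambda\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:criterion}]
Under (a) and (b), the left side of the inequality in Theorem~\ref{theorem:count} is $0$. Under (c), the right side is nonnegative. So equality holds and $\lambda\ne0$.

Conversely, assume $\lambda\ne0$ and the proviso. The lift of a distinguished constituent has even degree and a trivial central character. It is symplectic, automatically in degree $2$ and by the proviso in higher degrees. Hence $b_v\leq a_v$ for all $v\in S$, with equality everywhere exactly when (c) holds. The equality in Theorem~\ref{theorem:count} now forces both of its sides to vanish, which gives (a), (b) and (c).
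\end{proof}

\end{document}
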